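\documentclass[10pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}[1]{\langle #1\rangle}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}

\title{Cartan's second main theorem for subharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For a subharmonic family of ultrametric norms on a finite dimensional vector space, we show that the determinant is subharmonic. Among all matroids, this property characterizes the projective geometries. We deduce that Cartan's second main theorem, with its sharp constant $n+1$ and with no restriction on growth, is a theorem about subharmonic functions on $\R^m$. The potential theoretic method of Eremenko and Sodin gave the constant $2n$.
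\end{abstract}
\maketitle

\section{Introduction}
Let $f=(f_0,\dots,f_n)$ consist of linearly independent entire functions without common zeros. For a non-zero linear form $e$ on $\C^{n+1}$, put $u_e=\log|e\circ f|$. Up to bounded terms, the characteristic $T(r)$ and the counting function $N(r,e)$ are the means of $\max_i\log|f_i|$ and of $u_e$ over the circle $|z|=r$. For forms $e_1,\dots,e_q$ in general position, Cartan's second main theorem \cite{cartan} gives
\begin{equation}\label{smt}
(q-n-1)\,T(r)\le\sum_{i=1}^qN(r,e_i)+o(T(r))
\end{equation}
outside a small set of radii. Only the subharmonic functions $u_e$ enter into this inequality. They are tied together by the relations
\begin{equation}\label{triangle}
u_e\le\max_{a\in A}u_a+O(1)\qquad\text{for $e$ in the span of a finite set $A$.}
\end{equation}

Eremenko and Sodin \cite{eremenkosodin} (see also \cite{eremenkoicm}) discovered that for $n=1$ the second main theorem reduces to a statement of potential theory. For general $n$ their method yields (\ref{smt}) with $q-2n$ in place of $q-n-1$. It applies to degenerate curves as well, and for those $2n$ is optimal. The constant $n+1$ has been obtained by differentiating $f$, through Wronskians \cite{cartan} or associated curves \cite{ahlfors}. The same is true of Duval's theorem for pseudoholomorphic curves \cite{duval}. This leaves the problem of whether Cartan's theorem belongs to potential theory: \emph{does (\ref{triangle}) imply (\ref{smt}) for arbitrary subharmonic functions $u_e\not\equiv-\infty$?}

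What is missing is a substitute for the logarithm of the Wronskian. The obvious candidate is the smallest sum of $n+1$ of the functions $u_{e_1},\dots,u_{e_q}$, but it is not subharmonic, even if (\ref{triangle}) holds without error term (\S\ref{fixed}). We therefore let the basis vary and consider
$$\det u=\inf_B\ \sum_{b\in B}u_b$$
where $B$ runs through \emph{all} bases of the space of forms. For subharmonic functions of any number of real variables we prove the following.
\begin{enumerate}
\item If (\ref{triangle}) holds without error term, then \emph{$\det u$ is subharmonic}. The vector space can be replaced by a matroid if and only if that matroid is a projective geometry (Theorem \ref{det}).
\item \emph{The relations (\ref{triangle}) imply (\ref{smt})} outside a set of finite logarithmic measure, for unbounded $T$ of arbitrary growth (Theorem \ref{main}).
\end{enumerate}
Thus the problem has an affirmative answer. To pass from (1) to (2), we express (1) in terms of Riesz measures, apply it on small balls and sum.

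For $n=1$, statement (1) is a form of the theorem that the harmonic measures of three disjoint domains have no common part. In the plane that theorem is due to Bishop \cite{bishop} and to Eremenko, Fuglede and Sodin \cite{efs}. In higher dimensions it was proved by Tsirelson \cite{tsirelson} using Brownian filtrations, and later by Tolsa and Volberg \cite{tolsavolberg} using a blow-up. Our proof does not rely on these results. It has two classical ingredients. The first is the existence of a basis adapted to two norms at once, see Goldman and Iwahori \cite{goldmaniwahori}; its counterpart for two filtrations is used in diophantine approximation by Corvaja and Zannier \cite{corvajazannier}. The second is sup-convolution combined with Alexandrov's theorem, which we take from the theory of viscosity solutions \cite{cil}. The idea of replacing the $u_e$ by limits of rescaled functions, for which the error terms disappear, comes from \cite{eremenkosodin}.

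To our knowledge (1) and (2) are new for $n\ge2$, although we know of no printed conjecture in exactly this form. For holomorphic curves (2) gives nothing beyond Cartan's theorem, and we recover neither his truncation of multiplicities nor his logarithmic error term. Situations in which no Wronskian is available are described in \S\ref{examples}.

\section{Norms on projective geometries}

\subsection{Projective geometries}
By a \emph{matroid} we mean a non-empty set $E$, possibly infinite, with a closure operator $A\mapsto\spn{A}$ of finite character which has the exchange property, such that $\spn{\varnothing}=\varnothing$ and $E$ is spanned by a finite set. Its rank is denoted by $d$. The closed subsets are the \emph{flats}, and $F\vee G=\spn{F\cup G}$. A \emph{line} is a flat of rank $2$ and a \emph{hyperplane} is a flat of rank $d-1$. We write $\FF$ for the set of flats other than $\varnothing$ and $E$.

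A non-empty flat is itself a matroid. For a flat $D\ne E$, the quotient $E/D$ is the set $E\setminus D$ with closure $A\mapsto\spn{A\cup D}\setminus D$. Its flats correspond to the flats of $E$ containing $D$, with ranks lowered by $\rk D$.

\begin{definition}
A matroid is a \emph{projective geometry} if every line meets every hyperplane.
\end{definition}

These matroids are also known as modular. The main example is the set of non-zero vectors in a vector space of dimension $d=n+1$. Another is a set with at least two elements in which every pair is a basis. A basis $B$ is called \emph{adapted} to a chain of flats if every member $F$ of the chain is spanned by $B\cap F$.

\begin{proposition}\label{common}
Let $E$ be a projective geometry.
\begin{enumerate}
\item The non-empty flats and the quotients of $E$ are projective geometries.
\item Any two chains of flats have a common adapted basis.
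\end{enumerate}
\end{proposition}

\begin{proof}
(1) By extending bases, we see that a hyperplane of a flat $F$ has the form $F\cap H$ for a hyperplane $H$ of $E$. So it meets every line of $F$. Next, let $a,b$ span a line of $E/D$ and let $H\supseteq D$ be a hyperplane. The line $\spn{a,b}$ of $E$ is disjoint from $D$, so a point of $\spn{a,b}\cap H$ lies in $E\setminus D$.

(2) We use induction on $d$, the case $d=1$ being clear. Add $E$ to both chains. Let $H$ be a hyperplane containing all other members of the first chain. Let $G_0$ be the smallest member of the second chain which is not contained in $H$, and take $b\in G_0\setminus H$. If $G$ is a flat containing $b$ and $e\in G\setminus\spn{b}$, then the line $\spn{b,e}$ contains a point $c\in H$, and $e\in\spn{b,c}$. Hence $G=(G\cap H)\vee\spn{b}$. By induction, $H$ has a basis adapted to the intersections of both chains with $H$. Adding $b$ to it gives the required basis.
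\end{proof}

\subsection{The determinant of a norm}\label{norms}
We write norms logarithmically. A \emph{norm} on a matroid $E$ is a family $u=(u_e)_{e\in E}$ in $[-\infty,\infty)$ with
$$u_e\le\max_{a\in A}u_a\qquad\text{for $A$ finite and $e\in\spn{A}$.}$$
Equivalently, the sets $\{e\mid u_e\le t\}$ are flats. We call them the \emph{levels} of $u$. They form a chain, so $u$ takes at most $d$ values. We put
$$\det u=\min_B\ \sum_{b\in B}u_b$$
where $B$ runs through the bases of $E$. A basis has at most $\rk F$ elements in a level $F$, and a basis adapted to the levels has exactly $\rk F$. Comparing the $i$-th smallest values of $u$ on the two bases, we find that
\begin{equation}\label{adapted}
\det u=\sum_{b\in B}u_b\qquad\text{for every basis $B$ adapted to the levels of $u$.}
\end{equation}

For a non-empty flat $F$, put $u_F=\max_{e\in F}u_e$. This is also the maximum over any basis of $F$. If $u$ has finite values, its \emph{gaps} are the numbers
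$$v_F=\min_{G\supsetneq F}u_G-u_F\ \ge0\qquad(F\in\FF)$$
where $G$ runs through the flats strictly containing $F$. Let $t_1<\dots<t_s$ be the values of $u$, and let $F_1\subsetneq\dots\subsetneq F_s=E$ be the corresponding levels. Then $v_{F_i}=t_{i+1}-t_i$ for $i<s$, and all other gaps vanish. In particular, at most one gap of each rank is non-zero, and
\begin{equation}\label{gaps}
u_E-u_F=\sum_{G\supseteq F}v_G,\qquad\det u=d\,u_E-\sum_G\rk(G)\,v_G.
\end{equation}
Here and below, sums over flats are taken over $\FF$.

\section{Subharmonic norms}

\subsection{Fixed and variable bases}\label{fixed}
Let $\Omega\subset\R^m$ be a domain, $m\ge2$. Subharmonic functions are upper semicontinuous and not identically $-\infty$. We use two standard facts. An inequality between subharmonic functions which holds almost everywhere holds everywhere. A sequence of subharmonic functions which is locally bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $\Lloc$ to a subharmonic function \cite[Theorem 4.1.9]{hormander}.

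\begin{definition}
A \emph{subharmonic norm} on $E$ over $\Omega$ is a family $u=(u_e)_{e\in E}$ of subharmonic functions on $\Omega$ such that $u(x)$ is a norm for every $x\in\Omega$.
\end{definition}

Take four vectors $e_1,\dots,e_4$ in general position in $\C^3$, regarded as a matroid with four elements. The functions $0,0,x_1,x_1$ form a subharmonic norm on it, and the determinant is $\min(x_1,2x_1)$, which is not subharmonic. The reason is that the bases adapted for $x_1>0$ and for $x_1<0$ are different. A basis adapted on both sides has to contain a vector common to the planes spanned by $e_1,e_2$ and by $e_3,e_4$, and this matroid has none. We now show that a shortage of bases is the only obstruction.

\subsection{Subharmonicity of the determinant}

\begin{theorem}\label{det}
For a matroid $E$, the following are equivalent.
\begin{enumerate}
\item $E$ is a projective geometry.
\item For every subharmonic norm $u$ on $E$ over $\Omega$, the function $\det u$ is subharmonic.
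\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that a line $L$ is disjoint from a hyperplane $H$. We may assume $0\in\Omega$. Put $u_e=0$ for $e\in H$, $u_e=x_1$ for $e\in L$, and $u_e=\max(x_1,0)$ otherwise. The only level in $\FF$ is $H$ for $x_1>0$, and $L$ for $x_1<0$. So $u$ is a subharmonic norm with $\det u=\min(x_1,2x_1)$. This proves that (2) implies (1).

Assume (1) and let $u$ be a subharmonic norm. For a basis $B$, put $s_B=\sum_{b\in B}u_b$. The sets $\{(x,t)\mid s_B(x)<t\}$ are open in $\Omega\times\R$, so countably many of them have the same union as all of them. At a given point the $s_B$ take only finitely many values. Hence
\begin{equation}\label{countable}
\text{$\Omega$ is covered by countably many of the sets $\{\det u=s_B\}$.}
\end{equation}
In particular $\det u$ is finite almost everywhere.

Suppose first that there is a constant $c\ge0$ such that all functions $\tilde u_e=u_e+c|x|^2$ are convex, $\Omega$ being a ball. Then $\tilde u(x)$ is again a norm. Given $x,y\in\Omega$, Proposition \ref{common} provides a basis $B$ adapted to both $\tilde u(x)$ and $\tilde u(y)$. For $z=(1-t)x+ty$ with $0\le t\le1$, formula (\ref{adapted}) gives
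$$\det\tilde u(z)\le\sum_{b\in B}\tilde u_b(z)\le(1-t)\det\tilde u(x)+t\det\tilde u(y).$$
So $\det u+dc|x|^2$ is convex. It follows that $\Delta\det u$ is a measure whose singular part is non-negative.

By Alexandrov's theorem \cite[\S6.4]{evansgariepy}, a convex function has a second order Taylor expansion at almost every point, and the Hessian in this expansion is the density of the absolutely continuous part of its distributional Hessian. This applies to $\det u$ and to $s_B$. Their expansions agree at every density point of $\{\det u=s_B\}$ at which both exist. Since $s_B$ is subharmonic, the density of $\Delta\det u$ is non-negative almost everywhere on this set. By (\ref{countable}) we get $\Delta\det u\ge0$. As $\det u$ is continuous, it is subharmonic.

In general, take balls $\Omega_1\Subset\Omega_2\Subset\Omega$, and let $M\ge0$ be an upper bound for $u_E$ on $\overline\Omega_2$. For $K,\varepsilon>0$, put
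$$u_e^{K,\varepsilon}(x)=\sup_{y\in\overline\Omega_2}\Big(\max(u_e(y),-K)-\frac{|x-y|^2}{\varepsilon}\Big).$$
For every $x$ these numbers form a norm, and $u_e^{K,\varepsilon}+|x|^2/\varepsilon$ is convex. For $x\in\Omega_1$, only the points $y$ with $|x-y|^2\le\varepsilon(M+K)$ contribute. So for $\varepsilon$ small, independently of $e$, the function $u_e^{K,\varepsilon}$ is on $\Omega_1$ a supremum of translates of a subharmonic function, plus constants. Being continuous, it is subharmonic there. By the case already treated, $\det u^{K,\varepsilon}$ is subharmonic on $\Omega_1$.

As $\varepsilon\downarrow0$, the function $u_e^{K,\varepsilon}$ decreases to $\max(u_e,-K)$ by upper semicontinuity. This in turn decreases to $u_e$ as $K\to\infty$. The determinant is an infimum, so it commutes with both decreasing limits. Since $\det u$ is finite almost everywhere, it is subharmonic on $\Omega_1$.
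\end{proof}

The case of rank two reads as follows.

\begin{proposition}\label{two}
Let $v_i\ge0$ be countably many functions in $\Lloc(\Omega)$ with $v_iv_j=0$ almost everywhere for $i\ne j$. If $\sigma$ is a positive Radon measure with $\Delta v_i\le\sigma$ for all $i$, then $\sum_i(\Delta v_i)^+\le2\sigma$.
\end{proposition}

\begin{proof}
The statement is local, so we may take a subharmonic $w$ with $\Delta w=\sigma$. For a finite set $I$ of indices, let $E=I\sqcup\{a,b\}$ be the geometry in which every pair is a basis. Put $u_a=u_b=w$, and let $u_i$ be the subharmonic representative of $w-v_i$. This is a subharmonic norm, and its determinant is $2w-\sum_{i\in I}v_i$ almost everywhere. By Theorem \ref{det}, $\sum_{i\in I}\Delta v_i\le2\sigma$. Now pass to densities with respect to a common dominating measure, and take the supremum over $I$.
\end{proof}

Applied to positive multiples of the Green functions of three disjoint domains, away from the poles, this is the known theorem on triple points quoted in the introduction.

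\subsection{Riesz measures}
In the rest of this section $E$ is a countable projective geometry, so that $\FF$ is countable. We restate Theorem \ref{det} in a form which involves only measures.

\begin{definition}\label{admissible}
A family $(\mu_F)$ of positive Radon measures on $\Omega$, indexed by the non-empty flats, is \emph{admissible} if there are signed Radon measures $(\nu_F)_{F\in\FF}$, with $\sum_F|\nu_F|$ locally finite, such that:
\begin{enumerate}
\item[(a)] $\mu_E-\mu_F=\sum_{G\supseteq F}\nu_G$ for all $F\in\FF$.
\item[(b)] If $\sigma$ is a positive Radon measure and $\nu_F\le\sigma$ for all $F$ of rank $j$, then $\sum_{\rk F=j}\nu_F^+\le2\sigma$.
\item[(c)] $\sum_F\rk(F)\,\nu_F\le d\,\mu_E$.
\end{enumerate}
\end{definition}

By descending induction on the rank, (a) determines the $\nu_F$. It also shows that in (b) one may always take
\begin{equation}\label{sigma}
\sigma_j=\mu_E+\sum_{\rk G>j}|\nu_G|.
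\end{equation}

\begin{proposition}\label{exact}
If $u$ is a subharmonic norm on $E$, then the family $\mu_F=\Delta u_F$ is admissible.
\end{proposition}

\begin{proof}
The gaps $v_F$ are defined almost everywhere. By (\ref{gaps}) and Theorem \ref{det}, the series $\sum_Fv_F$ converges in $\Lloc$. Put $\nu_F=\Delta v_F$. Then (a) holds in the sense of distributions.

Suppose that the $\nu_G$ of rank $>j$ are measures and that $\sigma_j$ is locally finite, which is true for $j=d-1$. By (a), the $\nu_F$ of rank $j$ are measures bounded above by $\sigma_j$. At almost every point at most one $v_F$ of rank $j$ is non-zero, so Proposition \ref{two} gives (b) in rank $j$. For a smooth $\chi\ge0$ with compact support, we get
$$\sum_{\rk F=j}\nu_F^-(\chi)\le2\sigma_j(\chi)+\sum_{\rk F=j}\int v_F\,|\Delta\chi|<\infty.$$
So the induction continues, and $\sum_F|\nu_F|$ is locally finite. By (\ref{gaps}), (c) is the inequality $\Delta\det u\ge0$.
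\end{proof}

\subsection{Limits of approximate norms}
Admissibility persists in limits in which the functions themselves may diverge.

\begin{proposition}\label{limit}
Let $\Omega$ be a ball. For $k\ge1$ and for non-empty flats $F$, let $u_F^k$ be subharmonic on $\Omega$. Suppose that for all $F,G$ there are constants $\eta_k\to0$ with
\begin{equation}\label{join}
u^k_{F\vee G}-\eta_k\le\max(u_F^k,u_G^k)\le u^k_{F\vee G}+\eta_k.
\end{equation}
Suppose also that for each $F$ the measures $\Delta u^k_F$ have bounded mass and converge vaguely to $\mu_F$. Then $(\mu_F)$ is admissible.
\end{proposition}

\begin{proof}
We use induction on $d$. For $d=1$ there is nothing to prove. After subtracting from all $u^k_F$ a harmonic function depending only on $k$, we may assume that $u_E^k$ is the Newtonian or logarithmic potential of its Riesz measure. Then $u_E^k$ is bounded in $L^1(\Omega)$ and bounded above. By (\ref{join}), each sequence $u_F^k$ is bounded above. Along a diagonal subsequence, each $u_F^k$ either converges in $\Lloc$ to a subharmonic $w_F$ with $\Delta w_F=\mu_F$, or tends to $-\infty$ locally uniformly.

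By (\ref{join}), the flats of the second kind are closed under joins and under passage to non-empty subflats. So they are the non-empty subflats of a flat $D\ne E$. For $F\not\subseteq D$, (\ref{join}) gives $w_F=w_{F\vee D}$, and hence
\begin{equation}\label{modD}
\mu_F=\mu_{F\vee D}.
\end{equation}
The functions $w_{\spn{e}}$ with $e\notin D$ form a subharmonic norm on $E/D$, whose maximum over a flat $F\supsetneq D$ is $w_F$. Proposition \ref{exact} provides measures $\nu_G$ for $D\subsetneq G\subsetneq E$. If $D=\varnothing$, we are done.

Otherwise the induction hypothesis for $D$ provides measures $\nu_G$ for $\varnothing\ne G\subsetneq D$. We put
$$\nu_D=\mu_E-\mu_D-\sum_{G\supsetneq D}\nu_G,$$
and $\nu_G=0$ if $G$ is not comparable with $D$. For $F\not\subseteq D$, (a) follows from (\ref{modD}) and from (a) for $E/D$. For $F\subseteq D$, the right hand side of (a) equals $(\mu_D-\mu_F)+(\mu_E-\mu_D)$, as required. In a given rank, the non-zero $\nu_G$ all come from $D$, or all come from $E/D$, or reduce to $\nu_D$. This gives (b). With $d'=\rk D$, we finally have
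\begin{align*}
\sum_G\rk(G)\nu_G&=\sum_{G\subsetneq D}\rk(G)\nu_G+d'(\mu_E-\mu_D)+\sum_{G\supsetneq D}(\rk G-d')\nu_G\\
&\le d'\mu_D+d'(\mu_E-\mu_D)+(d-d')\mu_E=d\,\mu_E.\qedhere
\end{align*}
\end{proof}

\section{The second main theorem}

\subsection{Statement and normalizations}\label{setup}
Let $E$ be a projective geometry of rank $d$, and let $(u_e)_{e\in E}$ be subharmonic functions on $\R^m$. We assume that for $A\subset E$ finite and $e\in\spn{A}$ there is a constant $C(e,A)$ with
\begin{equation}\label{approx}
u_e\le\max_{a\in A}u_a+C(e,A).
\end{equation}
No uniformity of these constants is required. Let $N(r,e)$ be the mean of $u_e$ over the sphere $|x|=r$. Let $T(r)$ be the mean of $\max_{b\in B}u_b$ for a fixed basis $B$, and assume that $T$ is unbounded.

\begin{theorem}\label{main}
There is a set $Z\subset[1,\infty)$ of finite logarithmic measure with the following property. Let $e_1,\dots,e_q\in E$ and $c_1,\dots,c_q\ge0$ satisfy $\sum_{e_i\in F}c_i\le\rk F$ for all $F\in\FF$. Then
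$$\sum_{i=1}^qc_i\big(T(r)-N(r,e_i)\big)\le(d+o(1))\,T(r)\qquad(r\to\infty,\ r\notin Z).$$
In particular, if $d=n+1\le q$ and any $d$ of the $e_i$ form a basis, then (\ref{smt}) holds.
\end{theorem}

The function $T$ is continuous and non-decreasing. Fix $r_0\ge2$ with $T(r_0)\ge1$ and put
$$Z=\{r\ge r_0\mid T(r+rT(r)^{-1/3})\ge2T(r)\}.$$
This set has finite logarithmic measure by Borel's argument. Indeed, cover it from the left by intervals $[\rho_i,\rho_i+\rho_iT(\rho_i)^{-1/3}]$, where $\rho_i$ is the first point of $Z$ not to the left of the end of the previous interval. Then $T(\rho_{i+1})\ge2T(\rho_i)$, so the logarithmic lengths are summable.

We may assume that $E$ is countable. For this, start from $B\cup\{e_1,\dots,e_q\}$ and repeatedly adjoin a common point of every line and every hyperplane spanned by the elements obtained so far. The union is a countable projective geometry of rank $d$.

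Choose a basis of every non-empty flat $F$, using $B$ for $E$. From now on $u_F$ denotes the maximum of the $u_e$ over this basis, and $N_F(r)$ denotes its spherical mean. Thus $N_E=T$. By (\ref{approx}), the functions $\max(u_F,u_G)$ and $u_{F\vee G}$ are within a constant of each other, and $N(r,e)=N_{\spn{e}}(r)+O(1)$. There are also constants $C_F\ge0$ with
\begin{equation}\label{fmt}
-C_F\le N_F(r)\le T(r)+C_F\qquad(r\ge1).
\end{equation}

Let $r_k\to\infty$ outside $Z$, and put $T_k=T(r_k)$. It suffices to prove the theorem along a subsequence of every such sequence, so we pass to subsequences freely. We may assume that the limits
$$\tau_F=\lim\frac{T_k-N_F(r_k)}{T_k},\qquad\tau'_F=\lim\frac{T(r_k/2)-N_F(r_k/2)}{T_k},\qquad\theta=\lim\frac{T(r_k/2)}{T_k}$$
exist for all $F$.

\subsection{Distributing the defects over the flats}

\begin{proposition}\label{outer}
There are numbers $t_G\ge0$, $G\in\FF$, with $\tau_F=\sum_{G\supseteq F}t_G$ for all $F\in\FF$.
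\end{proposition}

\begin{proof}
For a finite set $S$ with $B\subseteq S\subseteq E$, put
$$u^S_e=\min\{\max_{a\in A}u_a\mid A\subseteq S,\ e\in\spn{A}\}.$$
At each point this is a norm, with levels $\spn{\{a\in S\mid u_a\le t\}}$. For $e\in S$, the functions $u_e^S$ and $u_e$ are within a constant of each other by (\ref{approx}). The gaps of $u^S$ are bounded by $\max_Su_a-\min_Su_a$, so they are integrable over spheres. Let $t_G^k$ be the mean over $|x|=r_k$ of the gap of $u^S$ at $G$, divided by $T_k$. If $S=S_k$ increases to $E$ slowly enough, then (\ref{gaps}) shows that $\sum_{G\supseteq F}t^k_G\to\tau_F$ for every $F$.

The flats form a countable closed subset of $\{0,1\}^E$, so the non-empty flats form a countable locally compact space. The sets $\{G\mid G\supseteq F\}$ with $F\ne\varnothing$ are compact and open, and they cover this space. One of them is $\{E\}$. Regard $t^k$ as a measure on the space, with no mass at $E$. These measures are bounded on compact sets, and a vague limit $t$ of a subsequence has the required property.
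\end{proof}

Our aim is the inequality $\sum_G\rk(G)t_G\le d$. On the sphere of radius $r_k/2$, the corresponding inequality is a direct consequence of Theorem \ref{det}.

\begin{proposition}\label{inner}
There are numbers $t'_G\ge0$, $G\in\FF$, with $\tau'_F=\sum_{G\supseteq F}t'_G$ for all $F\in\FF$ and $\sum_G\rk(G)t'_G\le d\theta$.
\end{proposition}

\begin{proof}
Let $P_k$ be the Poisson integral of $u_E$ in the ball $|x|<r_k$. Then $u_E\le P_k$ and $P_k(0)=T_k$. On the unit ball, put
$$w_e^k(x)=1+\frac{u_e(r_kx)-P_k(r_kx)}{T_k}.$$
We have $w^k_e\le1+o(1)$. The mean of $w^k_e$ over $|x|=s$ is $N(sr_k,e)/T_k$, which has a non-negative lower limit by (\ref{fmt}). So we may assume that each $w_e^k$ converges in $\Lloc$ to a subharmonic $w_e$. By (\ref{approx}), $w$ is a subharmonic norm.

The spherical means of a subharmonic function are monotone and continuous in the radius, so they converge under convergence in $\Lloc$. Hence all means of $w_e$ over spheres about $0$ are non-negative, and $w_e(0)\ge0$. This holds for \emph{every} $e$, so $\det w(0)\ge0$. By Theorem \ref{det}, the mean of $\det w$ over $|x|=1/2$ is non-negative. Let $t'_G$ be the mean over this sphere of the gap of $w$ at $G$. Both assertions now follow from (\ref{gaps}).
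\end{proof}

\subsection{From small balls to the whole ball}
If $T$ grows fast, then $\theta=0$ and Proposition \ref{inner} carries no information. To reach the radius $r_k$ we apply Proposition \ref{limit} on many small balls. We write $\BB_s$ for the open ball $|x|<s$.

\begin{proposition}\label{disintegrate}
There are a compact metric space $\KK$ and a finite positive measure $\pi$ on it with the following properties. Each point of $\KK$ determines a continuous function $\varphi\ge0$ supported in $\overline\BB_1$ and an admissible family $(\mu_F)$ on $\BB_2$. For every continuous function $\psi$, the number $\mu_F(\varphi\psi)$ depends continuously on the point. Moreover
\begin{equation}\label{average}
\int_\KK\mu_F(\varphi)\,d\pi=\lim\frac{N_F(r_k)-N_F(r_k/2)}{T_k}
\end{equation}
for every non-empty flat $F$.
\end{proposition}

\begin{proof}
In this proof, $C$ denotes constants depending only on $m$. Fix a large $k$. Put $U_F(x)=u_F(r_kx)$, $h=T_k^{-1/3}$ and $\delta=h/10$. For $1\le s\le2$, let
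$$g_s(x)=\frac1{|S^{m-1}|}\int_{\max(|x|,1/2)}^{\max(|x|,s)}t^{1-m}\,dt.$$
These functions are uniformly bounded and uniformly Lipschitz. Jensen's formula reads
\begin{equation}\label{jensen}
N_F(sr_k)-N_F(r_k/2)=(\Delta U_F)(g_s).
\end{equation}

Let $\chi\ge0$ be a Lipschitz function supported in $\overline\BB_1$ whose translates by the lattice $m^{-1/2}\Z^m$ sum to $1$. Let $X$ be the set of points $x\in\delta m^{-1/2}\Z^m$ with $|x|\le1+\delta$. On $|y|\le1+3\delta$ we have $g_{1+h}(y)\ge h/C$. Consequently
\begin{equation}\label{comparable}
C^{-1}g_{1+h}(x)\le g_{1+h}(y)\le Cg_{1+h}(x)\qquad(x\in X,\ |y-x|\le2\delta).
\end{equation}
Since $g_1\le g_{1+h}$, the functions
$$\varphi_x(z)=\chi(z)\,g_1(x+\delta z)/g_{1+h}(x)\qquad(x\in X)$$
are uniformly bounded and uniformly Lipschitz. So they lie in a compact set $\Phi$ of non-negative continuous functions supported in $\overline\BB_1$, which does not depend on $k$.

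Choose numbers $\varepsilon_F>0$, independent of $k$, with $\sum\varepsilon_F(1+C_F)\le1$. In this proof, such sums run over all non-empty flats. Let $\mu_{F,x}$ be the Riesz measure of $z\mapsto U_F(x+\delta z)$, restricted to $\overline\BB_2$, and put
$$a_x=h^{-1}+\sum\varepsilon_F\,\mu_{F,x}(\overline\BB_2),\qquad p_x=\delta^{m-2}g_{1+h}(x)\,a_x/T_k.$$
The mass of $\delta^{m-2}\mu_{F,x}$ is the mass of $\Delta U_F$ on the ball $|y-x|\le2\delta$. These balls have bounded overlap, and there are at most $C\delta^{-m}$ of them. Using (\ref{jensen}) and (\ref{comparable}), and then (\ref{fmt}) and $r_k\notin Z$, we get
$$\sum_{x\in X}p_x\le\frac C{T_k}\Big(h^{-3}+\sum\varepsilon_F\big(N_F(r_k+hr_k)-N_F(r_k/2)\big)\Big)\le C.$$
In particular the $a_x$ are finite. The partition of unity and (\ref{jensen}) give
\begin{equation}\label{discrete}
\sum_{x\in X}p_x\,\frac{\mu_{F,x}(\varphi_x)}{a_x}=\frac{N_F(r_k)-N_F(r_k/2)}{T_k}.
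\end{equation}

Let $\mathcal M_F$ be the space of positive measures on $\overline\BB_2$ of mass at most $1/\varepsilon_F$, with the weak topology. The points $\xi_x=(\varphi_x,(\mu_{F,x}/a_x)_F)$ lie in the compact metrizable space $\Phi\times\prod\mathcal M_F$. Let $\pi_k$ be the measure with mass $p_x$ at $\xi_x$ for each $x\in X$. We may assume that $\pi_k$ converges weakly to a measure $\pi$, and we let $\KK$ be the support of $\pi$. The continuity assertion is clear, and (\ref{discrete}) gives (\ref{average}).

A point of $\KK$ is the limit of points $\xi_x$ belonging to indices $k\to\infty$. Since $a_x\ge T_k^{1/3}\to\infty$, the corresponding functions $z\mapsto U_F(x+\delta z)/a_x$ satisfy (\ref{join}). By Proposition \ref{limit}, the limit measures form an admissible family on $\BB_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
At each point of $\KK$, let $(\nu_F)$ be the measures of Definition \ref{admissible}. By (a) and descending induction on the rank, $\nu_F(\varphi\psi)$ is a Borel function on $\KK$ for every continuous $\psi$. Taking suprema over a countable dense set of $\psi$ with $0\le\psi\le1$, we see that the $\nu_F^\pm(\varphi)$ are Borel functions as well. By (\ref{average}),
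$$\int\mu_E(\varphi)\,d\pi=1-\theta,\qquad\int(\mu_E-\mu_F)(\varphi)\,d\pi=\tau_F-\tau'_F.$$

We claim that for $1\le j<d$,
\begin{equation}\label{claim}
\sum_{\rk F=j}\int|\nu_F|(\varphi)\,d\pi<\infty,\qquad\int\nu_F(\varphi)\,d\pi=t_F-t'_F\quad(\rk F=j).
\end{equation}
Suppose this holds in all ranks $>j$. Then $\sigma_j(\varphi)$ is integrable, where $\sigma_j$ is defined by (\ref{sigma}). Let $F$ have rank $j$. By (a) we have $|\nu_F|\le\mu_F+\sigma_j$, and we may integrate (a) term by term. By Propositions \ref{outer} and \ref{inner},
$$\int\nu_F(\varphi)\,d\pi=\tau_F-\tau'_F-\sum_{G\supsetneq F}(t_G-t'_G)=t_F-t'_F.$$
Since $t_F\ge0$, it follows that $\int\nu_F^-(\varphi)\,d\pi\le\int\nu_F^+(\varphi)\,d\pi+t'_F$. Together with (b), this gives
$$\sum_{\rk F=j}\int|\nu_F|(\varphi)\,d\pi\le4\int\sigma_j(\varphi)\,d\pi+\sum_Ft'_F<\infty.$$
This proves (\ref{claim}).

We may therefore integrate (c) term by term, and we obtain $\sum_G\rk(G)(t_G-t'_G)\le d(1-\theta)$. Adding the inequality of Proposition \ref{inner} yields $\sum_G\rk(G)t_G\le d$. Hence
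$$\sum_ic_i\,\tau_{\spn{e_i}}=\sum_Gt_G\sum_{e_i\in G}c_i\le\sum_G\rk(G)\,t_G\le d,$$
which is the assertion along the sequence $r_k$. If any $d$ of the $e_i$ form a basis, then a flat $F\in\FF$ contains at most $\rk F$ of them, so we may take all $c_i=1$.
\end{proof}

\subsection{Examples}\label{examples}
The constant $d$ cannot be lowered. For $f=(1,e^z,\dots,e^{nz})$, the $n+1$ coordinate forms have $N(r,e)=0$. Pulling back by a projection $\R^m\to\C$ gives the same example for every $m\ge2$. Here are two cases in which the $u_e$ need not come from a holomorphic map.
\begin{enumerate}
\item Let $V$ be a complex vector space of dimension $n+1$ consisting of harmonic morphisms $\R^m\to\C$, that is, of harmonic functions $f$ with $\sum_i(\partial_if)^2=0$. For smooth $\phi$ we have $\Delta(\phi\circ f)=\frac12|\nabla f|^2(\Delta\phi)\circ f$. So $u_f=\log|f|$ is subharmonic for $f\ne0$, being the decreasing limit of $\frac12\log(|f|^2+\varepsilon)$.
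\item Let $z\mapsto K(z)\subset\C^{n+1}$ be an analytic set-valued function on $\C$ (compare \cite{slodkowski}). By this we mean an upper semicontinuous family of non-empty compact sets such that $\max_{w\in K(z)}\psi(z,w)$ is subharmonic or identically $-\infty$ for every plurisubharmonic $\psi$. If no linear hyperplane contains all the $K(z)$, then $u_e(z)=\log\max_{K(z)}|e|$ is subharmonic for every non-zero linear form $e$.
\end{enumerate}
In both cases (\ref{approx}) follows from the triangle inequality. So Cartan's inequality (\ref{smt}) holds as soon as $T$ is unbounded.

\end{document}
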